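\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\Res}{Res}
\numberwithin{equation}{section}

\begin{document}
\title{A note on irrational odd zeta values and polynomial weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof that, for every sufficiently large odd integer $s$, at least $\frac{1}{20000}\frac{s^{2/3}}{\log s}$ of the numbers $\zeta(3),\zeta(5),\ldots,\zeta(s)$ are irrational. This contains the lower bound $(1.192507\ldots-\varepsilon)\sqrt{s/\log s}$ of Lai and Yu.

We start from the elimination method of Fischler, Sprang and Zudilin. The new point is to eliminate with polynomial weights, found by the pigeonhole principle, instead of constant weights. After this change, crude inequalities suffice at every step.
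\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{Introduction}

The values of the Riemann zeta function at positive even integers are transcendental, by Euler's formula and Lindemann's theorem. The odd zeta values $\zeta(3),\zeta(5),\zeta(7),\ldots$ are expected to be transcendental too, but even their irrationality is open in general. For an odd integer $s\geqslant 3$, let $N(s)$ be the number of odd $i\in[3,s]$ for which $\zeta(i)$ is irrational.

Let us recall what is known. Ap\'ery \cite{Ap79} established the irrationality of $\zeta(3)$ in 1978, and Fauzan \cite{Fa26} posted a proof for $\zeta(5)$ in 2026. The linear independence theorem of Ball and Rivoal \cite{BR01,Ri00} gives $N(s)\geqslant\frac{1+o(1)}{1+\log 2}\log s$. In 2018, following ideas of Zudilin \cite{Zu18} and Sprang \cite{Sp18}, Fischler, Sprang and Zudilin \cite{FSZ19} reached $N(s)\geqslant 2^{(1-o(1))\log s/\log\log s}$. They used sums of the shape
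\begin{equation}\label{constant_weights}
\sum_{b} w_b\sum_{m} R_n\Big(\frac mb\Big),
\end{equation}
where $R_n$ is an explicit rational function. The inner sum is a linear form in $1$ and the numbers $b^i\zeta(i)$, and integer weights with $\sum_b w_bb^i=0$ remove $\zeta(i)$ from the total. In 2019, Lai and Yu let $b$ run over the integers whose Euler totient $\varphi(b)$ is below a given bound, and obtained the following result.

\begin{theorem}[Lai--Yu {\cite[Theorem 1.1]{LY20}}]\label{LaiYu}
Let $\varepsilon>0$. For every odd integer $s\geqslant s_0(\varepsilon)$,
\[ N(s)\geqslant (c_0-\varepsilon)\sqrt{\frac{s}{\log s}},\qquad
c_0=\sqrt{\frac{4\zeta(2)\zeta(3)}{\zeta(6)}\Big(1-\log\frac{\sqrt{4e^2+1}-1}{2}\Big)}=1.192507\ldots. \]
\end{theorem}

Lai \cite{La25} raised the constant to $1.284$ by a finer study of denominators. Fischler \cite{Fi21} showed that $0.21\sqrt{s/\log s}$ of these values are even linearly independent over $\mathbb Q$. The best bound for $N(s)$ that we know of is $2.78\sqrt{s\log\log s/\log s}$, due to Fischler, Lai, Sprang and Zudilin \cite{FLSZ26}, who combine the construction of \cite{LY20} with Hankel determinants.

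The purpose of this note is to give a simpler proof of Theorem \ref{LaiYu}. The argument yields more:

\begin{theorem}\label{MainThm}
For every sufficiently large odd integer $s$,
\[ N(s)\geqslant \frac{1}{20000}\,\frac{s^{2/3}}{\log s}. \]
\end{theorem}

The ratio of this bound to $\sqrt{s/\log s}$ tends to infinity, so Theorem \ref{LaiYu} follows at once.

The idea is the following. In \eqref{constant_weights}, the single function $R_n$ has to vanish on a long stretch of every lattice $\frac1b\mathbb Z$ in use, which is expensive. We replace $w_bR_n(t)$ by $P_b(t)f(t)$, where $f$ carries the poles and the polynomial $P_b$ is asked to have zeros only on its own lattice. The value $\zeta(i)$ still disappears if $\sum_b b^iP_b(t)=0$ identically, and Siegel's lemma provides such polynomials. For the non-vanishing, we let $f$ vary in a large vector space, which contains a function for which the first non-zero term of the series outweighs all the others.

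We quote only two results: the pigeonhole form of Siegel's lemma, and the Chebyshev-type bound $\operatorname{lcm}(1,\ldots,M)\leqslant 4^M$. The proof does not use the distribution of totient values, the prime number theorem, the asymptotic evaluation of a series, any determinant, or any optimization of parameters.

Several ingredients come from earlier work. The parity argument is that of \cite{BR01}. Elimination through the lattices $\frac1b\mathbb Z$ is from \cite{Zu18,Sp18,FSZ19}, and the use of many small denominators $b$ is from \cite{LY20}. Sprang \cite[Lemma 1.4]{Sp18} noticed that zeros between the poles control the denominator of the constant term. Fischler \cite{Fi21} applied Siegel's lemma to odd zeta values, with a different linear system, and Proposition \ref{consecutive} is a variant of a lemma in \cite[\S 3.3]{Fi21}. The sum \eqref{constant_weights} is treated as a signed discrete measure, tested against many functions, in \cite{FLSZ26}. Isolating a first term by a Chebyshev polynomial with added zeros is a known device of approximation theory; compare \cite{BEK99,KLS96}.

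Section \ref{Auxiliary} sets up the linear forms, and Section \ref{Arithmetic} bounds their denominators. Section \ref{Analysis} shows that they are small and not all zero. The weights are chosen in Section \ref{Elimination}, which completes the proof. Section \ref{Remarks} compares the argument with the earlier ones.

\section{Auxiliary functions and linear forms}
\label{Auxiliary}

Throughout, $s$ is an odd integer exceeding a suitable absolute constant, and $n$ is an integer which is sufficiently large in terms of $s$. We put
\[ B=\Big\lfloor \frac{s^{2/3}}{5000\log s}\Big\rfloor,\qquad D=200Bn,\qquad h=(s+1)n, \]
so that
\begin{equation}\label{parameters}
s^{D}\leqslant \exp\big(ns^{2/3}/25\big)\qquad\text{and}\qquad h\geqslant 3D.
\end{equation}
The letters $a$, $b$, $k$ always denote integers in the ranges
\[ D\leqslant a<2D,\qquad B<b\leqslant 2B,\qquad |k|\leqslant 2n. \]

\begin{definition}[polynomial weights]\label{weights}
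Let $E_a(y)=\binom{y+a}{2a+1}=\frac{1}{(2a+1)!}\prod_{j=-a}^{a}(y-j)$. A \emph{weight system} is a family of polynomials
\[ P_b(t)=\sum_a c_{a,b}E_a(bt),\qquad\text{where } c_{a,b}\in\mathbb Z \text{ and } 0<\sum_{a,b}|c_{a,b}|\leqslant s^{4D}. \]
\end{definition}

Each $P_b$ is odd, has degree less than $4D$, and takes integer values on $\frac1b\mathbb Z$. It vanishes at every $x\in\frac1b\mathbb Z$ with $|x|\leqslant 100n$, because then $|bx|\leqslant D\leqslant a$. The $E_a$ have distinct degrees, so some $P_b$ is non-zero. Until Section \ref{Elimination} we work with an arbitrary weight system.

\begin{definition}[test functions]\label{test}
Let $\mathcal G$ be the set of all products of $s+1$ functions taken, with repetitions allowed, from the list
\begin{equation}\label{g_m}
g_m(t)=\frac{(2m)!}{\prod_{j=-m}^{m}(t-j)}=\sum_{j=-m}^{m}\binom{2m}{m+j}\frac{(-1)^{m-j}}{t-j},\qquad n\leqslant m\leqslant 2n.
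\end{equation}
For $f$ in the real linear span of $\mathcal G$, we set
\[ S(f)=\sum_b\ \sum_{x\in\frac1b\mathbb Z,\ x>100n}P_b(x)f(x). \]
\end{definition}

Every $f\in\mathcal G$ is even and has degree at most $-2h$. By \eqref{parameters}, $P_bf$ is therefore an odd rational function of degree at most $-2$, and the series converge absolutely.

\begin{lemma}[linear forms]\label{LemmaLin}
For $f\in\mathcal G$ we have $S(f)=\rho_0+\rho_3\zeta(3)+\rho_5\zeta(5)+\cdots+\rho_s\zeta(s)$, where
\begin{align}
\rho_i&=\sum_k\Res_{t=k}\Big((t-k)^{i-1}f(t)\sum_b b^iP_b(t)\Big)\qquad (i=3,5,\ldots,s),\label{rho_i}\\
\rho_0&=\sum_{b,k}\ \sum_{x\in\frac1b\mathbb Z,\ k<x\leqslant 100n}\Res_{t=k}\frac{P_b(t)f(t)}{t-x}.\label{rho_0}
\end{align}
\end{lemma}

\begin{proof}
Fix $b$ and let $x$ run through $\frac1b\mathbb Z$. Since $P_b(k)=0$, the poles of $P_bf$ have order at most $s$, and
\[ P_b(t)f(t)=\sum_k\sum_{i=1}^{s}\frac{\alpha_{i,k}}{(t-k)^i},\qquad \alpha_{i,k}=\Res_{t=k}\,(t-k)^{i-1}P_b(t)f(t). \]
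The sum $\sum_k\alpha_{i,k}$ vanishes for $i=1$, as the degree is at most $-2$. It also vanishes for even $i$, as oddness gives $\alpha_{i,-k}=(-1)^{i+1}\alpha_{i,k}$. When the integer $Y$ tends to infinity,
\[ \sum_{100n<x\leqslant Y}\frac1{(x-k)^i}=b^i\sum_{m=1}^{bY}\frac1{m^i}-\sum_{k<x\leqslant 100n}\frac1{(x-k)^i}+o(1). \]
Multiplying by $\alpha_{i,k}$, summing over $i$ and $k$, and passing to the limit, we get
\[ \sum_{x>100n}P_b(x)f(x)=\sum_{i=3,5,\ldots,s}b^i\zeta(i)\sum_k\alpha_{i,k}-\sum_k\sum_{k<x\leqslant100n}\ \sum_{i=1}^s\frac{\alpha_{i,k}}{(x-k)^i}. \]
The last sum over $i$ is the residue of $P_b(t)f(t)/(x-t)$ at $t=k$, because $\frac1{x-t}=\sum_{i\geqslant1}\frac{(t-k)^{i-1}}{(x-k)^i}$ near that point. It remains to sum over $b$.
\end{proof}

\section{Arithmetic lemmas}
\label{Arithmetic}

Write $d_M=\operatorname{lcm}(1,\ldots,M)$. We use the elementary bound $d_M\leqslant 4^M$ (see \cite{Ha72}, which even gives $3^M$). Since $4\log4<6$, it shows that
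\begin{equation}\label{Delta}
\Delta:=\prod_{j=1}^{s+1}d_{\lfloor 4D/j\rfloor}\leqslant 4^{4D(1+\log(s+1))}\leqslant s^{6D}.
\end{equation}

\begin{proposition}\label{consecutive}
Let $M\leqslant 4D$. Omit at most $s+1$ terms from a list of $M$ consecutive integers, and let $\Pi$ be the product of the remaining ones. Then $M!$ divides $\Delta\Pi$.
\end{proposition}

\begin{proof}
Let $q$ be a power of a prime $p$. It divides at least $\lfloor M/q\rfloor-(s+1)$ of the factors of $\Pi$, and at least $\min(s+1,\lfloor M/q\rfloor)$ of the factors $d_{\lfloor 4D/j\rfloor}$ of $\Delta$. So it divides at least $\lfloor M/q\rfloor$ factors in all. Summing over $q=p,p^2,\ldots$ gives $v_p(\Delta\Pi)\geqslant v_p(M!)$.
\end{proof}

\begin{lemma}[arithmetic lemma]\label{LemmaAri}
For $f\in\mathcal G$ and $i=0,3,5,\ldots,s$, the number $\Delta\, d_{4n}^{\,s}\,\rho_i$ is an integer.
\end{lemma}

\begin{proof}
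By \eqref{rho_i} and \eqref{rho_0}, $\rho_i$ is an integer combination of residues $\Res_{t=k}Q(t)f(t)$, where
\[ Q(t)=(t-k)^{i-1}E_a(bt)\qquad\text{or}\qquad Q(t)=\frac{E_a(bt)}{bt-bx}\quad\text{with } bx\in\mathbb Z,\ |bx|\leqslant a. \]
In the second case the division just cancels one linear factor of $E_a(bt)$. In both cases the residue is the coefficient of $u^s$ in the product of the power series $Q(k+u)$ and $u^{s+1}f(k+u)$.

Let $0\leqslant\ell\leqslant s$. The coefficient of $u^\ell$ in $Q(k+u)$ is an integer combination of numbers $\Pi/(2a+1)!$, where $\Pi$ is the product of $bk-a,\ldots,bk+a$ with at most $\ell+1$ terms omitted. It lies in $\Delta^{-1}\mathbb Z$ by Proposition \ref{consecutive}.

By \eqref{g_m}, $ug_m(k+u)$ is an integer combination of $1$ and of fractions $u/(u+c)$ with $c\in\mathbb Z$ and $0<|c|\leqslant 4n$. So, for every $\ell$, its coefficient of $u^\ell$ lies in $d_{4n}^{-\ell}\mathbb Z$. This property is stable under products, hence it holds for $u^{s+1}f(k+u)$. The lemma follows.
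\end{proof}

\section{Analysis lemmas}
\label{Analysis}

Let $\mathcal X$ be the set of all $x>100n$ that lie in at least one of the lattices $\frac1b\mathbb Z$. Distinct points of $\mathcal X$ are at distance at least $1/(4B^2)$. Collecting terms, we have
\[ S(f)=\sum_{x\in\mathcal X}W(x)f(x),\qquad\text{where}\quad W(x)=\sum_{b:\ bx\in\mathbb Z}P_b(x)\in\mathbb Z. \]
For $x\geqslant 100n$, each factor $bx-j$ of $E_a(bx)$ has absolute value at most $6Bx$, while $M!\geqslant (M/e)^M$ gives $(2a+1)!\geqslant(100Bn)^{2a+1}$. Hence
\begin{equation}\label{E_bound}
|E_a(bx)|\leqslant (x/n)^{4D}\qquad(x\geqslant 100n),
\end{equation}
and $|W(x)|\leqslant(sx/n)^{4D}$ on $\mathcal X$. As $2h-4D\geqslant2$, it follows that for $100n\leqslant y\leqslant sn$,
\begin{equation}\label{tail}
\sum_{x\in\mathcal X,\ x>y}|W(x)|\Big(\frac yx\Big)^{2h}\leqslant\Big(\frac{sy}n\Big)^{4D}\sum_{x\in\mathcal X,\ x>y}\Big(\frac yx\Big)^2\leqslant s^{8D}(1+4B^2y)\leqslant s^{9D}.
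\end{equation}
Both lemmas of this section rest on this inequality.

\begin{lemma}[upper bound]\label{LemmaUpper}
For every $f\in\mathcal G$ we have $|S(f)|\leqslant 20^{-2h}s^{9D}$.
\end{lemma}

\begin{proof}
For $x>100n$ we have $0<g_m(x)\leqslant\big(\frac{2m}{x-m}\big)^{2m}\leqslant\big(\frac{5n}{x}\big)^{2n}$. Thus $0<f(x)\leqslant20^{-2h}(100n/x)^{2h}$, and we apply \eqref{tail} with $y=100n$.
\end{proof}

\begin{lemma}[non-vanishing]\label{LemmaNonzero}
There is an $f\in\mathcal G$ with $S(f)\neq0$.
\end{lemma}

\begin{proof}
By linearity, it is enough to find $F$ in the real span of $\mathcal G$ with $S(F)\ne0$. The quotient $g_m/g_{2n}$ is a polynomial in $t^2$ of degree exactly $2n-m$. So the quotients $f/g_{2n}^{s+1}$, for $f\in\mathcal G$, are polynomials in $t^2$, and each of the degrees $0,1,\ldots,h$ occurs. Therefore the span of $\mathcal G$ consists of the products of
\[ G(t)=t^{2h}g_{2n}(t)^{s+1} \]
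with all real polynomials in $1/t^2$ of degree at most $h$.

\smallskip
\emph{Step 1: the first non-zero term.} Choose $b$ with $P_b\neq0$. If $b$ has $\nu$ distinct prime factors, then $\nu+1\leqslant\log_2(4B)\leqslant\frac23\log_2 s\leqslant\log s$, so
\[ \varphi(b)\geqslant b\cdot\frac12\cdot\frac23\cdots\frac{\nu}{\nu+1}\geqslant\frac{B}{\log s}. \]
Hence the interval $(0,500n\log s]$ contains at least $400Bn=2D$ fractions with exact denominator $b$. Being odd and of degree less than $4D$, the polynomial $P_b$ has fewer than $2D$ positive zeros. So $P_b(x)\neq0$ for one of these fractions $x$, and necessarily $x>100n$. Moreover $W(x)=P_b(x)$, because $b$ has no other multiple in $(B,2B]$. Thus there is a least $x_0\in\mathcal X$ with $W(x_0)\neq0$, and $x_0\leqslant500n\log s$. Putting $\eta=s^{-2/3}$, we deduce that
\[ |W(x_0)|\geqslant1,\qquad x_0\leqslant sn,\qquad 4B^2x_0\leqslant 10DB\log s\leqslant D/\eta. \]

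\smallskip
\emph{Step 2: a polynomial with a peak.} Let $x_1<x_2<\cdots$ be the points of $\mathcal X$ beyond $x_0$, and let $u_j=(x_0/x_j)^2\in(0,1)$. From $x_j\geqslant x_0+j/(4B^2)$ we get $1/u_j\geqslant1+j\eta/D$. In particular,
\[ 1-u_j\geqslant\frac{j\eta}{2D}\quad(1\leqslant j\leqslant D),\qquad \frac1{u_D}\geqslant1+\eta\geqslant\cosh\sqrt\eta. \]
Let $T$ be the Chebyshev polynomial of degree $h-D$, so that $|T|\leqslant1$ on $[-1,1]$ and $T(\cosh v)=\cosh((h-D)v)$. The polynomial
\[ V(u)=T\Big(\frac u{u_D}\Big)\prod_{j=1}^{D}(u-u_j) \]
has degree $h$. It vanishes at $u_1,\ldots,u_D$ and is bounded by $1$ in absolute value on $[0,u_D]$, so $|V(u_j)|\leqslant1$ for all $j\geqslant1$. On the other hand, $h-D\geqslant sn/2$ and $D!\,(\eta/2D)^D\geqslant(\eta/2e)^D\geqslant s^{-D}$, whence
\begin{equation}\label{peak}
V(1)\geqslant\cosh\big((h-D)\sqrt\eta\,\big)\,s^{-D}\geqslant\tfrac12\exp\big(ns^{2/3}/2\big)\,s^{-D}>s^{9D}.
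\end{equation}
The last inequality holds because $s^{10D}\leqslant\exp(2ns^{2/3}/5)$ by \eqref{parameters}.

\smallskip
\emph{Step 3: the first term dominates.} The function $F(t)=V(x_0^2/t^2)\,G(t)/G(x_0)$ lies in the span of $\mathcal G$. For $t>2n$, the function
\[ t^{2h}G(t)=\bigg(\frac{(4n)!}{t\prod_{j=1}^{2n}(1-j^2/t^2)}\bigg)^{s+1} \]
is positive and decreasing. Hence $|F(x_j)|\leqslant(x_0/x_j)^{2h}$ for $j\geqslant1$, while $F(x_0)=V(1)$. By \eqref{tail} with $y=x_0$ and by \eqref{peak},
\[ |S(F)|\geqslant|W(x_0)|\,V(1)-\sum_{j\geqslant1}|W(x_j)|\Big(\frac{x_0}{x_j}\Big)^{2h}\geqslant V(1)-s^{9D}>0.\qedhere \]
\end{proof}

\section{Elimination procedure and proof of the theorem}
\label{Elimination}

We use Siegel's lemma in its simplest form, a consequence of the pigeonhole principle (see \cite[Lemma 2.9.1]{BG06}): \emph{a system of at most $U/2$ homogeneous linear equations in $U$ unknowns, with integer coefficients of absolute value at most $H$, where $H\geqslant1$, has a non-zero integer solution whose entries have absolute value at most $UH$.}

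\begin{proposition}\label{PropElim}
For every set $J\subset\{3,5,\ldots,s\}$ with $|J|\leqslant B/4$, there is a weight system such that $\sum_b b^iP_b(t)=0$ identically for all $i\in J$.
\end{proposition}

\begin{proof}
An odd polynomial of degree less than $4D$ is zero as soon as it has $2D$ positive zeros. So it suffices to solve
\[ \sum_{a,b}c_{a,b}\,b^iE_a(bx)=0\qquad(i\in J,\quad x=D+1,\ldots,3D). \]
There are $BD$ unknowns $c_{a,b}$ and $2D|J|\leqslant BD/2$ equations. The coefficients are integers, of absolute value at most $(2B)^s(600B)^{4D}$ by \eqref{E_bound}. Siegel's lemma gives an integer solution with
\[ 0<\sum_{a,b}|c_{a,b}|\leqslant(BD)^2(2B)^s(600B)^{4D}\leqslant s^{4D}, \]
since $600B\leqslant s/2$ and $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $J$ be the set of odd $i\in[3,s]$ with $\zeta(i)\notin\mathbb Q$, and suppose that $|J|\leqslant B/4$. Let $A\geqslant1$ be a common denominator of the values $\zeta(i)$ with $i\in\{3,5,\ldots,s\}\setminus J$. It does not depend on $n$.

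For each large $n$, take the weight system of Proposition \ref{PropElim}, and then take $f\in\mathcal G$ with $S(f)\neq0$ from Lemma \ref{LemmaNonzero}. By \eqref{rho_i}, $\rho_i=0$ for every $i\in J$. Lemmas \ref{LemmaLin} and \ref{LemmaAri} now show that $A\Delta d_{4n}^{\,s}S(f)$ is a non-zero integer. Using $d_{4n}^{\,s}\leqslant16^{2h}$, \eqref{Delta}, Lemma \ref{LemmaUpper} and \eqref{parameters}, we obtain
\[ 1\leqslant A\Delta d_{4n}^{\,s}|S(f)|\leqslant A\,s^{15D}\Big(\frac45\Big)^{2h}\leqslant A\bigg(e^{s^{2/3}}\Big(\frac45\Big)^{2s}\bigg)^{n}. \]
As $s$ is large, the right-hand side tends to $0$ when $n\to\infty$, a contradiction. Therefore
\[ 4N(s)=4|J|\geqslant B+1>\frac{s^{2/3}}{5000\log s}. \]
This proves Theorem \ref{MainThm}, and with it Theorem \ref{LaiYu}.
\end{proof}

\section{Remarks on polynomial weights}
\label{Remarks}

With constant weights, eliminating about $B$ zeta values requires a numerator with about $B^2n$ zeros, and each zero costs a factor of about $B$. This is why the bound of \cite{LY20} has the order $\sqrt{s/\log s}$. To reach the constant $c_0$ in that setting, every main term has to be known exactly, which calls for the density of the integers with $\varphi(b)\leqslant B$, the prime number theorem, and a rational length parameter close to its optimum. Our weights have degree $O(Bn)$, and the resulting power saving makes all constants irrelevant.

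The non-vanishing also becomes easier. In \cite{FSZ19,LY20,La25} it comes from a Laplace-type analysis, showing that the sums over different residue classes are asymptotically equal, together with a generalized Vandermonde determinant. In \cite{FLSZ26} it comes from a difference equation for a Cauchy--Stieltjes transform and the theory of Hankel matrices. Lemma \ref{LemmaNonzero} replaces these arguments by the triangle inequality. It is also the source of the exponent $2/3$: the peak in \eqref{peak} has to exceed the bound $s^{9D}$, whereas the final inequality of Section \ref{Elimination} only needs $B\log s$ to be a small multiple of $s$.

We have made no attempt to improve the constant $1/20000$. As it stands, the bound of Theorem \ref{MainThm} exceeds $c_0\sqrt{s/\log s}$ only from about $s=10^{32}$ on. This does not affect Theorem \ref{LaiYu}, which is asymptotic, but the explicit constructions remain preferable for moderate $s$. Like the other elimination arguments, ours gives no information on linear independence.

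\end{document}
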